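\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\overline{\mathcal M}}
\newcommand{\TT}{\mathsf T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lp}{(\!(}
\newcommand{\rp}{)\!)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\eps}{\varepsilon}
\newcommand{\done}{\hfill$\square$}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\title{On Equivariant Quantum $K$-Theory of Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Four general lines in projective space are met by two lines. If one of the four is removed, the lines meeting the other three move in a family parametrized by a conic. They can no longer be counted, but the family still has a holomorphic Euler characteristic. Quantum $K$-theory, introduced by Givental and Lee \cite{Gi,Lee}, organizes such Euler characteristics into a ring. Quantum cohomology, which records the finite counts, is recovered from this ring by taking leading terms.

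For a flag manifold $X$ and classes $a_1,\dots,a_N\in K(X)$, put
\[
\lp a_1,\dots,a_N\rp=\sum_d Q^d\,\chi\big(\MM_{0,N}(X,d),\ ev_1^*a_1\otimes\cdots\otimes ev_N^*a_N\big).
\]
Here $\MM_{0,N}(X,d)$ is the space of stable maps of genus zero and degree $d$, and $\MM_{0,2}(X,0)$ means $X$. The quantum product is defined by $\lp a\star b,c\rp=\lp a,b,c\rp$. It is commutative and associative, with unit $1=[\OO_X]$. Its structure constants are polynomials in $Q$ \cite{ACT,Ka1,Ka2}, and we write $QK(X)$ for the ring $(K(X)[Q],\star)$.

For the manifolds of partial flags in $\CC^n$, Kim \cite{Kim1} proved that the relations of quantum cohomology are the coefficients of the numerator of a continued fraction. He also expressed the Poincar\'e pairing as a residue with these relations as denominators, and he obtained both results equivariantly.

\bigskip

We prove the $K$-theoretic refinement of these results for every flag manifold $G/P$ of every simple group. The coefficients are integers, and nothing is completed or inverted.

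\bigskip

Let $G$ be a simply connected simple complex group with maximal torus $T$, weight lattice $\Lambda$ and Weyl group $W$. Let $\alpha_i$ and $\omega_i$, $i\in I=\{1,\dots,r\}$, be the simple roots and fundamental weights, and let $\rho=\sum\omega_i$. We take the Borel subgroup $B\supset T$ whose roots are negative and put $\OO(\lambda)=G\times_B\CC_\lambda$. Thus $V_k=H^0(G/B,\OO(\omega_k))$ is the $k$-th fundamental representation. For a parabolic subgroup $P\supset B$, let $I_P\subset I$ index the simple roots of its Levi factor, and let $I^P=I\setminus I_P$. The parameters of $QK(G/P)$ are the $Q_i$, $i\in I^P$. The exponent of $Q_i$ is the degree of $\OO(\omega_i)$ on a curve.

The relations are computed in a simply connected, simply laced group $\tilde G$ with a diagram automorphism $\sigma$:
\[
\begin{array}{c|ccccc}
G & A,D,E & B_n & C_n & F_4 & G_2\\ \hline
\tilde G & G & A_{2n-1} & D_{n+1} & E_6 & D_4\\
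\text{order of }\sigma & 1&2&2&2&3
\end{array}
\]
The set $I$ is the set of $\sigma$-orbits of nodes, and $\Lambda$ is the lattice of $\sigma$-invariant weights of $\tilde G$. Here $\alpha_i$ and $\omega_i$ are the sums of the simple roots and of the fundamental weights in the orbit $i$, and $\alpha_i^\vee$ is the restriction to $\Lambda$ of any simple coroot in that orbit. Let $\tilde V_k$ be the irreducible $\tilde G$-module of highest weight $\omega_k$, with the action of $\sigma$ that fixes a highest weight vector. Choose one node in each orbit $i$, and let $\varphi_i:SL_2\to\tilde G$ be its root homomorphism. The continued fraction is replaced by the product
\[
g(x,z)=\varphi_1\begin{pmatrix}z_1&x_1z_1-1\\1&x_1\end{pmatrix}\cdots\,
\varphi_r\begin{pmatrix}z_r&x_rz_r-1\\1&x_r\end{pmatrix},
\]
and the coefficients of its numerator are replaced by the traces
\[
\Sigma_k(x,z)=\tr\big(g(x,z)\,\sigma,\ \tilde V_k\big),\qquad k=1,\dots,r .
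\]
These are polynomials with integer coefficients. Let $\Sigma_k^P$ be the result of putting $x_j=0$ in $\Sigma_k$ for all $j\in I_P$.

\begin{thm}\label{main}
There is a ring isomorphism
\[
QK(G/P)\cong\ZZ\big[z_i\ (i\in I),\ x_i\ (i\in I^P)\big]\big/\big(\Sigma_1^P-\dim V_1,\ \dots,\ \Sigma_r^P-\dim V_r\big)
\]
under which $x_i=[\OO(-\omega_i)]$ and $Q_i=1-x_iz_i$ for $i\in I^P$. For classes represented by polynomials $a(x,z)$ and $b(x,z)$,
\[
\lp a,b\rp=\frac1{\prod_{i\in I^P}(1-Q_i)}\ \Res\,
\frac{a\,b\ dz_1\wedge\dots\wedge dz_r}{(\Sigma_1^P-\dim V_1)\cdots(\Sigma_r^P-\dim V_r)} .
\]
\end{thm}

In the residue one fixes complex numbers $Q_i\ne1$ and substitutes $x_i=(1-Q_i)/z_i$. The symbol $\Res$ then means the sum of the local Grothendieck residues at the common zeros of the denominators in $\CC^{I_P}\times(\CC^*)^{I^P}$. There are finitely many such zeros. The left side is a rational function of $Q$, see (\ref{euler}) below.

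\bigskip
\noindent{\bf Corollary} {\it The generating series $\lp a_1,a_2,a_3\rp$ of the three-point $K$-theoretic Gromov--Witten invariants of $G/P$ is given by the same formula, with the product of polynomials $a_1a_2a_3$ in place of $ab$.}

\bigskip
{\em Remarks.} 1) On $G/B$ the generator $z_i$ is the unique class with $[\OO(-\omega_i)]\star z_i=1-Q_i$. On $G/P$ it is the push-forward of this class, with $Q_j=1$ for $j\in I_P$. We prove that it exists. Its existence and its Schubert expansion can also be read from the Chevalley formula of \cite{LNS}. If $\omega_i$ is minuscule, then $z_i=[\OO(\omega_i)]$ on $G/B$ \cite[\S3]{BHIKY}. We do not give a closed formula for the Schubert classes as polynomials in $x$ and $z$.

2) In cohomology, the presentation of \cite{Kim1} was extended to all $G/B$ by Kim \cite{Kim2}, and Peterson's presentation for all $G/P$ was proved by Chow \cite{Ch}. In $K$-theory, the relation with the difference Toda lattice goes back to Givental--Lee \cite{GL} and Braverman--Finkelberg \cite{BF}. Presentations for $G/B$ were proved by Maeno--Naito--Sagaki \cite{MNS} in type $A$ and by Kouno--Naito \cite{KN} in type $C$. The relations belonging to minuscule weights were found in \cite{BHIKY}. The recent preprint \cite[Theorem 5.1]{qT} gives a presentation for general $G/B$, over power series in $Q$, by means of $q$-difference Toda Hamiltonians. For partial flag manifolds of type $A$, presentations are due to Gu et al.\ \cite{GM}, Huq-Kuruvilla \cite{Hu} and Amini et al.\ \cite{AHMOX}. The last of these papers descends from complete to partial flags by Kato's homomorphism, as we do. For sum and residue formulas on Grassmannians see \cite{GK,GG}. To our knowledge the presentation for general $G/P$, its residue formula, and the freeness assertion of Theorem \ref{equiv} are new. Section \ref{examples} recovers the continued fraction of \cite{Kim1}.

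\bigskip

Equivariant Euler characteristics define rings $QK_G(X)$ and $QK_T(X)$ in the same way. They are algebras over the representation rings $R(G)=\ZZ[c_1,\dots,c_r]$ and $R(T)=\ZZ[\Lambda]$, where $c_k$ is the character of $V_k$. In the $G$-equivariant ring our generators satisfy no relations at all.

\begin{thm}\label{equiv}
The ring $QK_G(G/P)$ is the polynomial ring
\[
\ZZ\big[z_i\ (i\in I),\ x_i\ (i\in I^P)\big].
\]
In it $x_i=[\OO(-\omega_i)]$, $Q_i=1-x_iz_i$ and $c_k=\Sigma_k^P(x,z)$. Consequently
\[
QK_T(G/P)\cong R(T)[z,x]\big/\big(\Sigma_1^P-c_1,\dots,\Sigma_r^P-c_r\big).
\]
The equivariant pairing is
\[
\lp a,b\rp=\frac1{\prod_{i\in I^P}(1-Q_i)}\ \Res\,
\frac{a\,b\ dz_1\wedge\dots\wedge dz_r}{(\Sigma_1^P-c_1)\cdots(\Sigma_r^P-c_r)} .
\]
\end{thm}

{\em Remarks.} 1) Theorem \ref{main} is the specialization $c_k=\dim V_k$. Its corollary follows from $\lp a_1,a_2,a_3\rp=\lp a_1\star a_2,a_3\rp$.

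2) The spectra of the rings $QK_G(G/P)$ are thus coordinate subspaces of one affine space $\mathbb A^{2r}_\ZZ$. The proof shows that the kernel of Kato's homomorphism $QK_T(G/B)\to QK_T(G/P)$ is generated by the classes $[\OO(-\omega_j)]$, $j\in I_P$.

3) For $\sigma=1$, the family $g(0,z)$ is Steinberg's cross-section \cite{St1}, and the characters of products such as $g(x,z)$ are the Coxeter--Toda Hamiltonians of \cite{HKKR}. For their relation to the affine Grassmannian see \cite{BFM,FT}. Identifying quantum relations through their commutativity is the idea of \cite{Kim2,GL}. We combine it with an estimate at infinity of the torus, of the kind used in rigidity arguments \cite{Ok}.

\section{Lemma}\label{lemma}

Restriction to the base point $o\in G/B$ identifies $K_G(G/B)$ with $\ZZ[\Lambda]$, and $[\OO(\lambda)]$ with $e^\lambda$. Put $A=QK_G(G/B)$, and let $\hat A=K_G(G/B)[[Q]]$ be its completion. The class $x_i=[\OO(-\omega_i)]$ is invertible modulo $Q$, so it has a quantum inverse $y_i\in\hat A$. For $\lambda=\sum\lambda_i\omega_i$ let $y^\lambda$ be the quantum product $\prod y_i^{\lambda_i}$. Since $y^\lambda\equiv e^\lambda$ modulo $Q$, we have an identification of rings
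\[
\hat A=\ZZ[y_1^{\pm1},\dots,y_r^{\pm1}][[Q_1,\dots,Q_r]] .
\]
In particular there are unique series $H_k$ such that $c_k\cdot1=H_k(y,Q)$ in $\hat A$. Our first task is to compute them.

We write degrees as $\beta=\sum\beta_i\alpha_i^\vee$, so that $Q^\beta=\prod Q_i^{\beta_i}$. Define a Poisson bracket by
\begin{equation}\label{bracket}
\{Q^\beta y^\lambda,\,Q^\gamma y^\mu\}=\big(\la\lambda,\gamma\ra-\la\mu,\beta\ra\big)\,Q^{\beta+\gamma}y^{\lambda+\mu}.
\end{equation}
The letter $\xi$ always denotes a real coweight with $\la\nu,\xi\ra\ne0$ for all nonzero $\nu\in\Lambda$. For a Laurent polynomial $f$, let $\deg_\xi f$ be the largest value of $\la\nu,\xi\ra$ on the exponents $\nu$ of $f$, with $\deg_\xi0=-\infty$. This degree is additive in products, so it extends to rational functions. We call $\beta$ {\em $\xi$-negative} if $\beta_i>0$ and $\la\alpha_i,\xi\ra<0$ for at least one $i$.

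\bigskip
\noindent{\bf Lemma} {\it Consider the following rules for a family of $r$ series $F_k=\sum_\beta Q^\beta f_{k,\beta}(y)$ in $\CC[y^{\pm1}][[Q]]$.

\smallskip
{\bf Limit}: $f_{k,0}=c_k(y)$, the character of $V_k$ written in the variables $y$.

\smallskip
{\bf Center}: Every exponent of $f_{k,\beta}$ is congruent to $\omega_k$ modulo the root lattice.

\smallskip
{\bf Commutation}: $\{F_k,F_l\}=0$ for all $k,l$.

\smallskip
{\bf Growth}: $\deg_\xi f_{k,\beta}\le\deg_\xi c_k$ for every $\xi$. The inequality is strict if $\beta$ is $\xi$-negative.

\smallskip
{\bf Line}: After putting $Q_j=0$ for all $j\ne i$, the coefficient of $y^{\omega_i}$ in $F_i$ is $1-Q_i$.

\smallskip
\noindent At most one family obeys these rules. The family $(H_k)$ obeys them, and so does $(\Sigma_k)$ after the substitution
\begin{equation}\label{subst}
x_i=y_i^{-1},\qquad z_i=(1-Q_i)y_i .
\end{equation}
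Hence $H_k=\Sigma_k$.}

\bigskip

In particular $\Sigma_k$ depends neither on the chosen nodes nor on the order of the factors of $g$. The lemma gives the relations of the completed ring of $G/B$ only. To obtain Theorem \ref{equiv} we must still remove the completion, pass to $G/P$ and compute the pairing.

Section \ref{defs} states the results that we quote, and proves an estimate for the $J$-function and a formula for the traces. The lemma is proved in section \ref{rules}, and Theorem \ref{equiv} in section \ref{gens}.

\section{Definitions and estimates}\label{defs}

\subsection{Quantum $K$-rings}\label{known}

Let $X=G/P$, and let $W_P$ be the Weyl group of the Levi factor. The module $K_G(X)=\ZZ[\Lambda]^{W_P}$ is free of rank $|W/W_P|$ over $R(G)$, and the pairing $\chi(a\otimes b)$ on it is perfect. The groups $K_T(X)$ and $K(X)$ are obtained from it by extending scalars to $R(T)$ and to $\ZZ$ (see \cite{St2} and \cite[\S1]{KL}). So the quantum product is defined over $R(G)$, and $QK_T(X)$ and $QK(X)$, with their pairings, are obtained from $QK_G(X)$ by the same extensions. On $G/B$ we have Weyl's formula
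\begin{equation}\label{weyl}
\chi(f)=\Delta^{-1}\sum_{w\in W}\det(w)\,w(e^\rho f),\qquad \Delta=e^\rho\prod_{\alpha>0}(1-e^{-\alpha}).
\end{equation}

We quote three results. They are known $T$-equivariantly, and they restrict to $K_G(X)\subset K_T(X)$.

1. The submodule $K_G(X)[Q]$ is closed under $\star$ (\cite{ACT,Ka1,Ka2}; see also \cite[Corollary 1.2]{CL}).

2. Extend the push-forward along $G/B\to G/P$ by $Q_i\mapsto Q_i$ for $i\in I^P$ and $Q_j\mapsto1$ for $j\in I_P$. The result is a surjective ring homomorphism
\[
\pi_P:QK_G(G/B)\longrightarrow QK_G(G/P).
\]
This is Kato's theorem \cite{Ka2}, with a second proof in \cite{CL}. Note that $\pi_P(x_j)=0$ for $j\in I_P$. Indeed, the projection factors through a $\mathbb P^1$-bundle on whose fibers $\OO(-\omega_j)$ has degree $-1$.

3. In every effective degree, the two-point invariant of $a$ and $1$ equals $\chi(a)$ (see \cite{BCLM}). Since $\lp a,b\rp=\lp a\star b,1\rp$, this gives
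\begin{equation}\label{euler}
\lp a,b\rp=\frac{\chi(a\star b)}{\prod_{i\in I^P}(1-Q_i)},
\end{equation}
where $\chi$ is extended linearly in $Q$.

\subsection{Shift operators}\label{shift}

From here until section \ref{generators}, $X=G/B$. Let $L$ be the cotangent line at the first marked point of $\MM_{0,2}(X,\beta)$, and put
\[
\TT(a)=a+\sum_{\beta\ne0}Q^\beta\,ev_{1*}\Big(\frac{ev_2^*a}{1-qL}\Big),\qquad
J(Q,q)=\TT(1)=\sum_\beta Q^\beta J_\beta .
\]
The coefficients are rational functions of $q$ and the $e^\lambda$. The operator $\TT$ is $R(G)$-linear, and we extend it linearly in $q$ and $Q$. Let $q^{Q_i\partial_{Q_i}}$ be the substitution $Q_i\mapsto qQ_i$. We use the following facts.

\smallskip
(i) The commuting operators $\mathcal A_i=\TT^{-1}\circ e^{-\omega_i}q^{Q_i\partial_{Q_i}}\circ\TT$ preserve the module $\mathcal K=\big(K_G(X)\otimes\CC[q^{\pm1}]\big)[[Q]]$.

(ii) At $q=1$, the operator $\mathcal A_i$ is quantum multiplication by $x_i$.

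(iii) For $s\in\mathcal K$ one has $\lp s,1\rp=\chi\big(\TT(s)\cdot J(Q,q^{-1})\big)$, with the classical product on the right.

\smallskip
\noindent Fact (i) is due to Givental--Tonita and Iritani--Milanov--Tonita \cite[\S2.5]{IMT}. Fact (ii) is \cite[Corollary 2.9]{IMT} together with \cite[Lemma 6]{ACT}. For their $T$-equivariant form see \cite{ACT} and \cite[\S1.4]{Ka2}. It implies the $G$-equivariant form, because the matrix of $\TT$ in an $R(G)$-basis of $K_G(X)$ has $W$-invariant entries. Fact (iii) is \cite[Proposition 2.3]{IMT}. It is a formal consequence of the WDVV and string equations, which hold equivariantly.

Modulo $Q$, the operator $\mathcal A_i$ is multiplication by $e^{-\omega_i}$. So it is invertible on $\mathcal K$, and we put $Y^\lambda=\prod\mathcal A_i^{-\lambda_i}$. Then
\begin{equation}\label{Y}
Y^\lambda Q^\beta=q^{-\la\lambda,\beta\ra}Q^\beta Y^\lambda,\qquad
\TT(Y^\lambda1)=\sum_\delta Q^\delta q^{-\la\lambda,\delta\ra}e^\lambda J_\delta .
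\end{equation}
Consider the algebra of series $D=\sum Q^\beta h_\beta(Y)$, where the $h_\beta$ are Laurent polynomials over $\CC[q^{\pm1}]$. Since $Y^\lambda1\equiv e^\lambda$ modulo $Q$, the map $D\mapsto D(1)$ is a bijection from this algebra to $\mathcal K$. Define
\[
\hat H_k=\sum_\beta Q^\beta\hat h_{k,\beta}(Y)\qquad\text{by}\qquad \hat H_k(1)=c_k .
\]
By (ii), $\hat H_k$ specializes to $H_k$ at $q=1$, $Y=y$. Applying $\TT$ to the defining equation gives
\begin{equation}\label{rec}
\sum_{\gamma+\delta=\beta}\hat h_{k,\gamma}^{(\delta)}\,J_\delta=c_k\,J_\beta ,
\end{equation}
where $h^{(\delta)}$ is obtained from $h$ by replacing each $Y^\lambda$ with $q^{-\la\lambda,\delta\ra}e^\lambda$.

\subsection{The $J$-function at infinity}

We treat $q$ as a constant when taking $\deg_\xi$. On rational functions with $\deg_\xi\le0$ there is a ring homomorphism $\lim_\xi$ to the constants. It is the ratio of the leading coefficients if the degree is zero, and it is zero if the degree is negative. We apply it to series in $Q$ coefficientwise.

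\begin{prop}\label{Jbound}
For all $\beta$ and $\xi$ we have $\deg_\xi J_\beta\le0$. The inequality is strict if $\beta$ is $\xi$-negative.
\end{prop}

{\em Proof.} Let $\beta\ne0$ and $M=ev_1^{-1}(o)\subset\MM_{0,2}(X,\beta)$. Then $J_\beta$ is the $T$-equivariant Euler characteristic of $1/(1-qL)$ on $M$. The stack $\MM_{0,2}(X,\beta)$ is smooth, proper and irreducible \cite{FP,KP}, and $ev_1$ is a Zariski locally trivial fibration. So $M$ is smooth, proper and irreducible too.

Replace $T$ by a finite cover, so that weights may be fractional. By localization,
\[
J_\beta=\sum_F\chi\Big(F,\ \frac1{(1-qL)\,\lambda_{-1}(N_F^*)}\Big),
\]
where $F$ runs over the components of the fixed locus. Let $\eta$ be the weight of $L|_F$, and let $\nu$ run over the weights of $N_F^*$. Apply the Riemann--Roch theorem for stacks \cite{To} and expand in the nilpotent Chern roots. The term of $F$ becomes a finite linear combination of products of factors
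\[
(1-\zeta qe^\eta)^{-1},\qquad(1-\zeta e^\nu)^{-1},
\]
where the $\zeta$ are roots of unity. In each product, $\eta$ and every $\nu$ occur at least once. These factors have degrees $-\max(0,\la\eta,\xi\ra)$ and $-\max(0,\la\nu,\xi\ra)$. Hence $\deg_\xi J_\beta\le0$, and equality requires a component $F$ with
\begin{equation}\label{sink}
\la\eta,\xi\ra\le0\quad\text{and}\quad\la\nu,\xi\ra\le0\ \text{ for all }\nu .
\end{equation}

Suppose that such an $F$ exists and that $\beta_i>0$. We show that $\la\alpha_i,\xi\ra\ge0$. Let $p,p'\in V_i$ be nonzero sections of $\OO(\omega_i)$ of weights $\omega_i$ and $\omega_i-\alpha_i$. Then $p(o)\ne0$, and the sections vanishing at $o$ form the $B$-submodule generated by $p'$. If $p'$ vanished on all curves of the $B$-stable family $M$, so would this submodule. The curves would then be contracted by the linear system of $\OO(\omega_i)$, contrary to $\beta_i>0$.

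Thus $p'/p$ pulls back to a nonzero function near the first marked section of the universal curve over $M$. Let $n$ be its order of vanishing along that section. Its leading coefficient is a nonzero section of $L^n$ on $M$, of weight $-\alpha_i$. As $M$ is smooth and irreducible, this section vanishes to some finite order $m\ge0$ along $F$. Its leading term there is a nonzero section of $L^n\otimes\operatorname{Sym}^mN_F^*$ of the same weight. Therefore
\[
-\alpha_i=n\eta+\nu_1+\dots+\nu_m
\]
for some weights $\nu_j$ of $N_F^*$. Now (\ref{sink}) gives $\la\alpha_i,\xi\ra\ge0$. \done

\subsection{Twisted traces}\label{traces}

We use Jantzen's theorem \cite{Ja,KLP}: for $\mu\in\Lambda$, the trace of $\sigma$ on the weight space $(\tilde V_k)_\mu$ is the multiplicity of $\mu$ in $V_k$. Recall also that $W$ is a subgroup of the Weyl group of $\tilde G$, the reflection $s_i$ being the product of the commuting reflections in the orbit $i$.

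For $\mu=\sum\mu_i\omega_i$ put
\[
[\mu]=\prod_{\mu_i>0}z_i^{\mu_i}\prod_{\mu_i<0}x_i^{-\mu_i}.
\]
Under (\ref{subst}) this becomes $y^\mu\prod_{\mu_i>0}(1-Q_i)^{\mu_i}$.

\begin{prop}\label{traceform}
Let $m_i=\left(\begin{smallmatrix}z_i&b_i\\b_i'&x_i\end{smallmatrix}\right)$ be arbitrary elements of $SL_2$, and put $Q_i=1-x_iz_i=-b_ib_i'$. Then
\[
\tr\big(\varphi_1(m_1)\cdots\varphi_r(m_r)\,\sigma,\ \tilde V_k\big)=\Sigma_k(x,z)=\sum_\mu p_{k,\mu}(Q)\,[\mu].
\]
The sum is over the $\sigma$-invariant weights of $\tilde V_k$, and $p_{k,\mu}\in\ZZ[Q]$. The constant term of $p_{k,\mu}$ is the multiplicity of $\mu$ in $V_k$. If $\mu\in W\omega_k$, then $p_{k,\mu}=1$.
\end{prop}

{\em Proof.} Decompose all operators into blocks between weight spaces. The factor $\varphi_i(m_i)$ changes weights by multiples $n_i\tilde\alpha_i$ of the simple root $\tilde\alpha_i$ at the chosen node. A term of the trace starting at a weight $\mu$ requires $\mu-\sigma\mu=\sum n_i\tilde\alpha_i$. Average this equation over the powers of $\sigma$. The left side becomes zero, and the averages of the $\tilde\alpha_i$ are linearly independent. Hence all $n_i=0$ and $\sigma\mu=\mu$. So only the diagonal blocks at invariant weights contribute.

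Use a weight basis of the $\ZZ$-form of $\tilde V_k$ generated by a highest weight vector. This form is stable under $\sigma$. The entries of the diagonal block of $\varphi_i(m_i)$ at $\mu$ lie in $\ZZ[SL_2]$. They have weight $\mu_i$ under both left and right multiplication by the diagonal torus. The two weights of $z_i,x_i,b_i,b_i'$ are $(1,1)$, $(-1,-1)$, $(1,-1)$, $(-1,1)$. So the entries lie in $z_i^{\mu_i}\ZZ[Q_i]$ if $\mu_i\ge0$, and in $x_i^{-\mu_i}\ZZ[Q_i]$ if $\mu_i\le0$. This gives the stated form of the trace. In particular the trace depends only on $x$ and $z$.

Taking all $m_i$ diagonal shows that $p_{k,\mu}(0)$ is the trace of $\sigma$ on $(\tilde V_k)_\mu$, and Jantzen's theorem applies. If $\mu\in W\omega_k$, the weight space is a line, spanned by a highest or a lowest weight vector for each $\varphi_i$. The block of $\varphi_i(m_i)$ is then exactly $z_i^{\mu_i}$ or $x_i^{-\mu_i}$. So $p_{k,\mu}$ is constant, and it equals $1$. \done

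\section{Rules}\label{rules}

{\bf A proof of the limit and center rules:}

For $H_k$, the limit rule says that $\star$ is the tensor product modulo $Q$. The center of $G$ acts trivially on the spaces of stable maps. So $\star$ respects the grading of $K_G(X)$ by central characters, and this is the center rule.

For $\Sigma_k$, the limit rule is contained in Proposition \ref{traceform}. If $\mu$ is an invariant weight of $\tilde V_k$, then $\omega_k-\mu$ is a $\sigma$-invariant sum of simple roots of $\tilde G$. Thus
\begin{equation}\label{dom}
\omega_k-\mu\in\textstyle\sum_i\ZZ_{\ge0}\,\alpha_i ,
\end{equation}
which gives the center rule.

\bigskip
{\bf A proof of the commutation rule:}

The operators $\hat H_k$ are $R(G)$-linear. So $\hat H_k\hat H_l(1)=c_kc_l=\hat H_l\hat H_k(1)$, and hence $[\hat H_k,\hat H_l]=0$. By (\ref{Y}),
\[
[Q^\beta Y^\lambda,Q^\gamma Y^\mu]=\big(q^{-\la\lambda,\gamma\ra}-q^{-\la\mu,\beta\ra}\big)\,Q^{\beta+\gamma}Y^{\lambda+\mu}.
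\]
Dividing by $1-q$ and putting $q=1$ gives (\ref{bracket}). Therefore $\{H_k,H_l\}=0$.

For $\Sigma_k$ we use the standard $r$-matrix argument \cite{STS}. Let $\mathbf r=\sum e_\alpha\wedge f_\alpha$, summed over the positive roots of $\tilde G$, with $[e_\alpha,f_\alpha]=\alpha^\vee$. This element is $\sigma$-invariant. Let $\Pi=\mathbf r^R-\mathbf r^L$ be the difference of the corresponding right and left invariant bivector fields on $\tilde G$. Multiplication in $\tilde G$ carries the product bivector to $\Pi$. Each $\varphi_i$ carries the analogous bivector of $SL_2$ to $\Pi$. Indeed, $\mathbf r-e_{\tilde\alpha_i}\wedge f_{\tilde\alpha_i}$ comes from the invariant pairing between the nilradicals of two opposite minimal parabolic subalgebras. It is therefore fixed by $\varphi_i(SL_2)$, and its right and left translates agree along that subgroup. Hence the map $(m_i)\mapsto\prod\varphi_i(m_i)$ from $SL_2^r$ to $\tilde G$ preserves brackets.

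The functions $\tau_k(g)=\tr(g\sigma,\tilde V_k)$ satisfy $\tau_k(hg)=\tau_k(g\,\sigma(h))$. So $v^R\tau_k=(\sigma v)^L\tau_k$ for every $v$ in the Lie algebra, and
\[
\Pi(d\tau_k,d\tau_l)=(\sigma\mathbf r-\mathbf r)^L(d\tau_k,d\tau_l)=0 .
\]
By Proposition \ref{traceform}, $\tau_k$ pulls back to $\Sigma_k(x,z)$. So the $\Sigma_k$ commute on $SL_2^r$. On the $i$-th factor one computes $\mathbf r^R(dz_i,dx_i)=b_ib_i'$ and $\mathbf r^L(dz_i,dx_i)=-b_ib_i'$. The bracket of $z_i$ with $x_i$ is thus $-2Q_i$, and variables with different indices commute. On the other hand, (\ref{bracket}) and (\ref{subst}) give $\{z_i,x_i\}=-Q_i$, and again different indices commute. The two brackets are proportional on $\CC[x,z]$, so $\{\Sigma_k,\Sigma_l\}=0$.

\bigskip
{\bf A proof of the growth rule:}

For $H_k$ we prove the inequalities for $\hat h_{k,\beta}$ by induction on $\sum\beta_i$. This suffices, since putting $q=1$ cannot raise the degree of a Laurent polynomial. As $J_0=1$, equation (\ref{rec}) reads
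\[
\hat h_{k,\beta}^{(0)}=c_kJ_\beta-\sum_{\gamma+\delta=\beta,\ \delta\ne0}\hat h_{k,\gamma}^{(\delta)}J_\delta .
\]
By Proposition \ref{Jbound} and induction, every term on the right has degree at most $\deg_\xi c_k$. If $\beta$ is $\xi$-negative, then so is one of $\gamma,\delta$ in each decomposition. In that case every term has strictly smaller degree.

For $\Sigma_k$, choose $w$ such that $w^{-1}\xi$ is dominant. Then $\deg_\xi c_k=\la w\omega_k,\xi\ra$. By (\ref{dom}) applied to $w^{-1}\mu$, every invariant weight $\mu\ne w\omega_k$ of $\tilde V_k$ has a smaller pairing with $\xi$. If $\la\alpha_i,\xi\ra>0$, then $w^{-1}\alpha_i$ is positive and $\la w\omega_k,\alpha_i^\vee\ra\ge0$. If $\la\alpha_i,\xi\ra<0$, then $\la w\omega_k,\alpha_i^\vee\ra\le0$. So Proposition \ref{traceform} gives
\begin{equation}\label{lead}
\Sigma_k=y^{w\omega_k}\prod_{i:\ \la\alpha_i,\xi\ra>0}(1-Q_i)^{\la w\omega_k,\alpha_i^\vee\ra}+(\text{terms of smaller }\deg_\xi).
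\end{equation}
No $\xi$-negative $\beta$ occurs in the leading term, and the rule follows.

\bigskip
{\bf A proof of the line rule:}

For $\Sigma_i$ this is (\ref{lead}) with $w=1$. For $H_i$, put $Q_j=0$ for $j\ne i$ and take $\xi$ dominant. A stable map of degree $d\alpha_i^\vee$ through $o$ lies in the Schubert line through $o$ with cotangent weight $-\alpha_i$. The $J$-function of $\mathbb P^1$ \cite{GL} therefore gives
\[
J_{d\alpha_i^\vee}=\prod_{m=1}^d\frac1{(1-q^m)(1-q^me^{-\alpha_i})}.
\]
Hence $\lim_\xi J$ is the series $E(Q_i)=\sum_dQ_i^d/\prod_{m=1}^d(1-q^m)$. It satisfies $E(qQ_i)=(1-Q_i)E(Q_i)$.

Let $h(Q_i)$ be the coefficient of $Y^{\omega_i}$ in $\hat H_i$. Divide (\ref{rec}), for $k=i$, by $e^{\omega_i}$. The bound just proved for $\hat h_{i,\gamma}$ allows us to apply $\lim_\xi$, and we get $h(Q_i)E(Q_i/q)=E(Q_i)$. So $h=1-Q_i/q$, which is $1-Q_i$ at $q=1$.

\bigskip
{\bf A proof of uniqueness:}

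Suppose that two different families obey the rules. Choose $\beta$ with $\sum\beta_i$ minimal such that the differences $d_k$ of their $Q^\beta$-coefficients are not all zero. By the limit rule $\beta\ne0$. Let $\partial_\beta$ be the derivation $y^\lambda\mapsto\la\lambda,\beta\ra y^\lambda$. Subtract the $Q^\beta$-coefficients of the two commutation rules. By minimality, what remains is
\[
d_l\,\partial_\beta c_k-d_k\,\partial_\beta c_l=0 .
\]
So there is a nonzero rational function $S$ on $T$ with $d_k=S\,\partial_\beta c_k$ for all $k$.

We first find the poles of $S$. The Jacobian $\det(\partial_{\alpha_j^\vee}c_k)$ is $W$-anti-invariant with highest term $y^\rho$, so it equals $\Delta(y)$. By Cramer's rule $S\Delta$ is regular. Thus $S$ has at most simple poles, along components of the hypersurfaces $y^\alpha=1$. At a general point of such a component $\Delta$ vanishes to first order, so the differential of $(c_1,\dots,c_r)$ has a one-dimensional kernel. This kernel is spanned by $\alpha^\vee$, because the reflection $s_\alpha$ fixes the point and preserves the $c_k$. Unless $\beta$ is proportional to $\alpha^\vee$, some $\partial_\beta c_k$ is nonzero at the point, and $S$ is regular there.

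Next we bound its growth. Let $w^{-1}\xi$ be dominant, and choose $k$ with $\la w\omega_k,\beta\ra\ne0$. Then $\deg_\xi\partial_\beta c_k=\deg_\xi c_k$, and the growth rule gives
\begin{equation}\label{Sbound}
\deg_\xi S\le0,\qquad\text{with strict inequality if $\beta$ is $\xi$-negative.}
\end{equation}
The inequality is strict for every antidominant $\xi$. If $\beta$ is not proportional to a coroot, then $S$ is a Laurent polynomial. By (\ref{Sbound}) it is constant, and then zero. This is a contradiction.

So $\beta$ is a multiple of $\alpha^\vee$ for a positive root $\alpha$, and $S=f/(1-y^\alpha)$ with $f$ a Laurent polynomial. By (\ref{Sbound}), each exponent $\nu$ of $f$ satisfies $\la\nu,\xi\ra\le\max(0,\la\alpha,\xi\ra)$ for all $\xi$. It therefore lies on the segment from $0$ to $\alpha$. By the center rule it lies in the root lattice, in which $\alpha$ is primitive. Hence
\[
S=\frac{a+b\,y^\alpha}{1-y^\alpha},\qquad a,b\in\CC .
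\]
An antidominant $\xi$ in (\ref{Sbound}) gives $a=0$.

If $\alpha$ is not simple, at least two of the $\beta_i$ are positive. Choose $\xi$ slightly negative on one of the corresponding simple roots, and large and positive on all other simple roots. Then $\beta$ is $\xi$-negative and $\la\alpha,\xi\ra>0$, so (\ref{Sbound}) gives $b=0$. If $\alpha=\alpha_i$, compare leading terms in $d_i=S\partial_\beta c_i$ for dominant $\xi$. The coefficient of $y^{\omega_i}$ in $d_i$ is $-b\beta_i$, so the line rule gives $b=0$. In both cases $S=0$, again a contradiction. The lemma is proved. \done

\section{Generators and residues}\label{gens}

Put $R=R(G)[Q]$. The ring $A$ is free of rank $|W|$ over $R$, and it is a domain because $\hat A$ is. We define $z_i=(1-Q_i)y_i\in\hat A$. By the lemma, $c_k=\Sigma_k(x,z)$ in $\hat A$.

\subsection{Eigenvalues}

Let $\Jac=\det(y_j\,\partial\Sigma_k/\partial y_j)$, with derivatives taken at fixed $Q$. Modulo $Q$ it is $\Delta(y)$. Let $\CC(T)$ be the field of rational functions in the $e^\lambda$. By Hensel's lemma there are unique series $u_j\in\CC(T)[[Q]]$ with constant term $1$ such that $y_j=e^{\omega_j}u_j$ solves the equations $\Sigma_k(y,Q)=c_k$. Substituting this solution defines an $R$-algebra homomorphism
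\[
\eps:\hat A\longrightarrow\CC(T)[[Q]] .
\]
Put $\eps_w=w\circ\eps$, with $W$ acting on $\CC(T)$. For $a\in\ZZ[\Lambda]$ we have $\eps_w(a)\equiv w(a)$ modulo $Q$. So the matrix of values of the $\eps_w$ on an $R(G)$-basis of $\ZZ[\Lambda]$ is invertible over $\CC(T)[[Q]]$. It follows that the $\eps_w(a)$, $w\in W$, are the eigenvalues of multiplication by $a\in A$ on the $R$-module $A$.

\begin{prop}\label{eigen}
Let $w^{-1}\xi$ be dominant. All coefficients of the series $u_j$ and $e^{-w\rho}\eps(\Jac)$, and of their inverses, have $\deg_\xi\le0$. Moreover
\[
{\lim}_\xi\,u_j=\begin{cases}(1-Q_j)^{-1}&\text{if }\la\alpha_j,\xi\ra>0,\\ 1&\text{if }\la\alpha_j,\xi\ra<0,\end{cases}
\qquad {\lim}_\xi\,e^{-w\rho}\eps(\Jac)=\det w .
\]
\end{prop}

{\em Proof.} Let $\OO_\xi\subset\CC(T)$ be the local ring of functions with $\deg_\xi\le0$. Divide the $k$-th equation for $u$ by $e^{w\omega_k}$. By (\ref{lead}), its coefficients then lie in $\OO_\xi[Q]$, and its image under $\lim_\xi$ is
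\[
\prod_jv_j^{\la w\omega_k,\alpha_j^\vee\ra}=1 .
\]
Here $v_j=(1-Q_j)u_j$ if $\la\alpha_j,\xi\ra>0$, and $v_j=u_j$ otherwise. The matrix of exponents has determinant $\det w=\pm1$. So Hensel's lemma applies over $\OO_\xi$, which gives $u_j\in\OO_\xi[[Q]]$, and the limit equations force $\lim_\xi v_j=1$. By (\ref{lead}) again, $e^{-w\omega_k}\eps(y_j\partial\Sigma_k/\partial y_j)$ lies in $\OO_\xi[[Q]]$ and has limit $\la w\omega_k,\alpha_j^\vee\ra$. Taking the determinant gives the claim on $\Jac$. The constant terms of all the series in the statement are units of $\OO_\xi$, so their inverses lie in $\OO_\xi[[Q]]$ too. \done

\subsection{Generators}\label{generators}

{\em The class $z_i$ lies in $A$.} The determinant of multiplication by $x_i$ on $A$ is
\[
\prod_w\eps_w(x_i)=\prod_ww(u_i)^{-1},
\]
because $\sum_ww\omega_i=0$. Its coefficients lie in $R(G)$. By Proposition \ref{eigen} they have $\deg_\xi\le0$ for all $\xi$, so they are constants and can be computed by $\lim_\xi$. Exactly half of the $w$ satisfy $\la\alpha_i,w^{-1}\xi\ra>0$. Hence
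\begin{equation}\label{norm}
\det(x_i\star)=(1-Q_i)^{|W|/2}.
\end{equation}

Take $P$ with $I_P=\{i\}$, and let $N\subset K_G(G/B)$ be the pull-back of $K_G(G/P)$. It is free of rank $|W|/2$ over $R(G)$. By the projective bundle theorem $K_G(G/B)=N\oplus e^{-\omega_i}N$, and the push-forward is the projection to the first summand. So
\[
\ker\pi_P=(1-Q_i)N[Q]\ \oplus\ (e^{-\omega_i}N)[Q].
\]
This is a free $R$-module, and its inclusion in $A$ has determinant $(1-Q_i)^{|W|/2}$. Since $\pi_P$ is a ring homomorphism that kills $x_i$, multiplication by $x_i$ maps $A$ into $\ker\pi_P$. By (\ref{norm}), this map $A\to\ker\pi_P$ has unit determinant, so it is onto. In particular $1-Q_i\in x_i\star A$, that is, $z_i\in A$.

\medskip
{\em The ring $A$ equals $\ZZ[x,z]$.} The elements $x_i,z_i$ are algebraically independent, because the $y_i,Q_i$ are. Since $Q_i=1-x_iz_i$ and $c_k=\Sigma_k(x,z)$, we have
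\[
R\subset\ZZ[x,z]\subset A .
\]
So $A$ is integral over $\ZZ[x,z]$. The $e^{-\omega_i}$ generate the fraction field of $\ZZ[\Lambda]$, which has degree $|W|$ over that of $R(G)$. We can therefore choose $|W|$ monomials in the $e^{-\omega_i}$, with nonnegative exponents, that are linearly independent over $R(G)$. The corresponding quantum monomials in the $x_i$ have nonzero determinant in an $R$-basis of $A$, as one sees at $Q=0$. This determinant multiplies $A$ into $\ZZ[x,z]$. Thus $A$ lies in the fraction field of $\ZZ[x,z]$. A polynomial ring over $\ZZ$ is integrally closed, so $A=\ZZ[x,z]$.

\medskip
{\em Passage to $G/P$.} Let $P$ be arbitrary. Since $\pi_P(x_j)=0$ for $j\in I_P$, we obtain a surjection
\[
\ZZ\big[z_i\ (i\in I),\ x_i\ (i\in I^P)\big]\longrightarrow QK_G(G/P).
\]
The source is a domain of Krull dimension $1+r+|I^P|$. The target is free of finite positive rank over $\ZZ[c_1,\dots,c_r][Q_i\ (i\in I^P)]$, so it has the same dimension. A proper quotient of the source has smaller dimension. Hence the surjection is an isomorphism. It sends $x_i$ to $[\OO(-\omega_i)]$, $1-x_iz_i$ to $Q_i$, and $\Sigma_k^P$ to $c_k$. Together with the extension of scalars in section \ref{known}, this proves the presentations in Theorem \ref{equiv}.

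\subsection{Residues}

We use the standard properties of Grothendieck residues in \cite[Chapter 5]{GH}. Begin with $G/B$. Since $A=\ZZ[x,z]$ is finite over $R$, the map
\[
(z,x)\longmapsto(\Sigma_1,\dots,\Sigma_r,\ x_1z_1,\dots,x_rz_r)
\]
is a finite self-map of $\CC^{2r}$. Write $dz=dz_1\wedge\dots\wedge dz_r$, and define $dx$ likewise. We have $d(x_iz_i)=-dQ_i$, and $dy_i/y_i\equiv dz_i/z_i$ modulo $dQ_i$. Hence
\[
\bigwedge_kd\Sigma_k\wedge\bigwedge_id(x_iz_i)=\Jac\,\bigwedge_i\frac{dz_i}{z_i}\wedge\bigwedge_iz_i\,dx_i=\Jac\ dz\wedge dx ,
\]
so the Jacobian of this map is $\Jac$. For $f\in A$ put
\begin{equation}\label{global}
\mathcal R(f)=\Res\frac{f\,z_1\cdots z_r\ dz\wedge dx}{\prod_k(\Sigma_k-c_k)\,\prod_i(x_iz_i+Q_i-1)},
\end{equation}
summed over all common zeros in $\CC^{2r}$. Because the map is finite, this is an entire function of the parameters $(c,Q)$. At regular values it is the trace of $fz_1\cdots z_r/\Jac$, which is rational. So $\mathcal R(f)$ is a polynomial in $(c,Q)$.

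\begin{prop}\label{chi}
For all $f\in A$ we have $\chi(f)=\mathcal R(f)$.
\end{prop}

{\em Proof.} By (\ref{euler}) we must compare the two functionals
\[
\ell_1(f)=\lp f,1\rp,\qquad
\ell_2(f)=\frac{\mathcal R(f)}{\prod(1-Q_i)}=\sum_w\frac{\eps_w(fy^\rho)}{\eps_w(\Jac)} .
\]
Both are $R$-linear. They extend by continuity to $\hat A$, with values in $\CC[c][[Q]]$. Fix a dominant $\xi$. We claim that for every $\lambda\in\Lambda$, all coefficients of $\ell_1(y^\lambda)$ and of $\ell_2(y^\lambda)$ satisfy
\begin{equation}\label{est}
\deg_\xi\ \le\ \max_w\,\la w(\lambda+\rho)-\rho,\ \xi\ra .
\end{equation}

For $\ell_1$, fact (iii) and (\ref{Y}) give
\[
\lp Y^\lambda1,1\rp=\sum_{\gamma,\delta}Q^{\gamma+\delta}q^{-\la\lambda,\delta\ra}\,\chi\big(e^\lambda J_\delta(q)J_\gamma(q^{-1})\big).
\]
By (\ref{weyl}) and Proposition \ref{Jbound}, the coefficients satisfy (\ref{est}). They lie in $\CC[c][q^{\pm1}]$, so the bound persists at $q=1$, where $Y^\lambda1$ becomes $y^\lambda$.

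For $\ell_2$, apply Proposition \ref{eigen} to $w^{-1}\xi$. It shows that the $w$-th summand of $\ell_2(y^\lambda)$ is $e^{w(\lambda+\rho)-\rho}$ times an element of $\OO_\xi[[Q]]$. This proves the claim.

For $\lambda=0$ the bound is zero. A $W$-invariant Laurent polynomial with $\deg_\xi\le0$ is constant, so $\ell_2(1)$ can be computed by $\lim_\xi$. Only the summand $w=1$ survives, and we get
\[
\ell_2(1)=\prod(1-Q_i)^{-1}=\ell_1(1).
\]

Suppose that $\ell_1\ne\ell_2$. Choose $\beta$ with $\sum\beta_i$ minimal such that the $Q^\beta$-coefficient of $(\ell_1-\ell_2)(a)$ is nonzero for some $a\in K_G(G/B)$. This coefficient is $R(G)$-linear in $a$. The classical pairing is perfect, so the coefficient equals $\chi(va)$ for a nonzero $v\in\CC[\Lambda]$. By minimality, $\chi(ve^\lambda)$ is also the $Q^\beta$-coefficient of $(\ell_1-\ell_2)(y^\lambda)$. It therefore satisfies (\ref{est}).

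Given $w$, choose $\lambda$ so that $w(\lambda+\rho+\nu)$ is strictly dominant for $\nu=0$ and for every exponent $\nu$ of $v$. By (\ref{weyl}), $\deg_\xi\chi(ve^\lambda)$ is the maximum of $\la w(\lambda+\rho+\nu)-\rho,\xi\ra$ over the exponents of $v$. So (\ref{est}) gives $\la w\nu,\xi\ra\le0$ for each exponent $\nu$. This holds for every $w$, and $\sum_ww\nu=0$. Hence $\la\nu,\xi\ra=0$, so $\nu=0$ and $v$ is a constant. Then $v=\chi(v)$ is the $Q^\beta$-coefficient of $(\ell_1-\ell_2)(1)=0$. This is a contradiction. \done

\medskip
Now let $P$ be arbitrary. Euler characteristics are preserved by push-forward. So $\chi(\pi_Pf)$ is the value of (\ref{global}) at $Q_j=1$, $j\in I_P$. Fix $Q_i\ne1$ for $i\in I^P$. Then $z_i\ne0$ for $i\in I^P$ at every common zero of the denominators. The last $r$ denominators factor as $z_i\psi_i$, where
\[
\psi_j=x_j\quad(j\in I_P),\qquad\psi_i=x_i-(1-Q_i)/z_i\quad(i\in I^P).
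\]
At a common zero where some $\psi_j\ne0$, the numerator lies in the local ideal of the denominators, so the local residue vanishes. At the other zeros, the transformation law cancels the factors $z_i$ against the numerator $z_1\cdots z_r$. The functions $(z,\psi)$ are coordinates there, with $dz\wedge d\psi=dz\wedge dx$. Taking the residue along $\psi=0$, we obtain
\[
\chi(\pi_Pf)=\Res\frac{(\pi_Pf)\ dz}{\prod_k(\Sigma_k^P-c_k)} .
\]
The zeros in this formula lie in a fiber of a finite map, so there are finitely many. Since $\pi_P$ is surjective, (\ref{euler}) now gives the residue formula. This completes the proof of Theorem \ref{equiv}, and with it that of Theorem \ref{main}. \done

\subsection{Examples}\label{examples}

{\em The group $Sp_4$.} Let $\alpha_1$ be the short simple root. Then $\tilde G=SL_4$, $\tilde V_1=\wedge^2\CC^4$, and $\tilde V_2$ is the adjoint representation. The only invariant weight that is not extremal is the zero weight of $\tilde V_2$. On its weight space, the block of $\varphi_i(m_i)$ is $h\mapsto h-Q_i\tilde\alpha_i(h)\tilde\alpha_i^\vee$. One finds
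\begin{align*}
\Sigma_1&=z_1+x_1z_2+z_1x_2+x_1,\\
\Sigma_2&=z_2+z_1^2x_2+(1-2Q_1+Q_1Q_2)+x_1^2z_2+x_2 .
\end{align*}
Putting $x_1=0$, and so $Q_1=1$, gives the three-dimensional quadric. Putting $x_2=0$, and so $Q_2=1$, gives $\mathbb P^3$. In the second case one checks that
\[
1-\Sigma_1x_1+(\Sigma_2+1)x_1^2-\Sigma_1x_1^3+x_1^4=Q_1 ,
\]
which is the familiar relation for projective space. Traces taken in $Sp_4$ itself would miss the term $Q_1Q_2$, so the passage to $\tilde G$ is needed.

\medskip
{\em Partial flags in $\CC^n$.} Consider flags of dimensions $s_0<\dots<s_l=n$. Put $s_{-1}=0$, $k_m=s_m-s_{m-1}$ and $x_0=x_n=\Sigma_0^P=\Sigma_n^P=1$. All fundamental weights are minuscule. By Proposition \ref{traceform}, $\sum_kt^k\Sigma_k^P$ is a sum over words of length $n$ in the letters $0$ and $1$. Each letter $1$ has weight $t$. A pair $10$ in positions $i,i+1$ has weight $z_i$, and a pair $01$ has weight $x_i$. So inside each block of length $k_m$ the word must have the form $1\cdots10\cdots0$.

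At each boundary $i=s_m$, $m<l$, write $z_i=x_i^{-1}-Q_ix_i^{-1}$. If only the first summands are kept, the sum factors into the polynomials
\[
C_m(t)=1+\sum_{0<j<k_m}t^jx_{s_{m-1}}z_{s_{m-1}+j}+t^{k_m}d_m,\qquad d_m=x_{s_{m-1}}/x_{s_m}.
\]
Choosing the second summand at $s_m$ forces block $m$ to consist of ones and block $m+1$ to consist of zeros. It replaces $C_mC_{m+1}$ by $-Q_{s_m}d_mt^{k_m}$. Hence $\sum_kt^k\Sigma^P_k$ is the numerator of
\[
C_0-\cfrac{Q_{s_0}d_0\,t^{k_0}}{C_1-\cfrac{Q_{s_1}d_1\,t^{k_1}}{\ddots-\cfrac{Q_{s_{l-1}}d_{l-1}\,t^{k_{l-1}}}{C_l}}}\ .
\]

Let $E_m$ be the tautological subquotient of rank $k_m$. For minuscule $\mu$, the monomial $[\mu]$ is the class of $\OO(\mu)$ on $G/B$, by a result of Naito and Sagaki (see \cite[\S3]{BHIKY}). So $C_m(t)$ is $\sum_jt^j[\wedge^jE_m^*]$, up to a multiple of $Q_{s_m}$. Apply the Chern character, put $t=-e^{-s}$ with $\deg s=1$, and give $Q_{s_m}$ the degree $k_m+k_{m+1}$. The lowest term of a quantum $K$-product is the quantum cup product \cite{BM}. The lowest term of $C_m$ is the Chern polynomial of $E_m$ in the variable $s$, and that of $-Q_{s_m}d_mt^{k_m}$ is $(-1)^{k_m+1}Q_{s_m}$. The result is the continued fraction of \cite{Kim1}.

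\begin{thebibliography}{99}

\bibitem{AHMOX} K. Amini, I. Huq-Kuruvilla, L. C. Mihalcea, D. Orr, W. Xu, {\em Toda-type presentations for the quantum K theory of partial flag varieties}, arXiv:2504.07412.

\bibitem{ACT} D. Anderson, L. Chen, H.-H. Tseng, {\em On the finiteness of quantum K-theory of a homogeneous space}, with an appendix by H. Iritani, arXiv:1804.04579.

\bibitem{BFM} R. Bezrukavnikov, M. Finkelberg, I. Mirkovi\'c, {\em Equivariant ($K$-)homology of affine Grassmannian and Toda lattice}, arXiv:math/0306413.

\bibitem{BHIKY} K. Brahma, Y. Huang, T. Ikeda, T. Kouno, K. Yamaguchi, {\em Minuscule relations in quantum $K$-theory of flag varieties}, arXiv:2609.21360.

\bibitem{BF} A. Braverman, M. Finkelberg, {\em Semi-infinite Schubert varieties and quantum $K$-theory of flag manifolds}, J. Amer. Math. Soc. 27 (2014).

\bibitem{BCLM} A. Buch, S. Chung, C. Li, L. C. Mihalcea, {\em Euler characteristics in the quantum $K$-theory of flag varieties}, Selecta Math. 26 (2020).

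\bibitem{BM} A. Buch, L. C. Mihalcea, {\em Quantum $K$-theory of Grassmannians}, Duke Math. J. 156 (2011).

\bibitem{Ch} C. H. Chow, {\em On D. Peterson's presentation of quantum cohomology of $G/P$}, arXiv:2210.17382.

\bibitem{CL} C. H. Chow, N. C. Leung, {\em Quantum $K$-theory of $G/P$ and $K$-homology of affine Grassmannian}, arXiv:2201.12951.

\bibitem{FT} M. Finkelberg, A. Tsymbaliuk, {\em Multiplicative slices, relativistic Toda and shifted quantum affine algebras}, arXiv:1708.01795.

\bibitem{FP} W. Fulton, R. Pandharipande, {\em Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem{Gi} A. Givental, {\em On the WDVV equation in quantum $K$-theory}, Michigan Math. J. 48 (2000).

\bibitem{GL} A. Givental, Y.-P. Lee, {\em Quantum $K$-theory on flag manifolds, finite-difference Toda lattices and quantum groups}, Invent. Math. 151 (2003).

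\bibitem{GK} V. Gorbounov, C. Korff, {\em Quantum integrability and generalised quantum Schubert calculus}, Adv. Math. 313 (2017).

\bibitem{GH} P. Griffiths, J. Harris, {\em Principles of Algebraic Geometry}, Wiley, 1978.

\bibitem{GG} W. Gu, J. Guo, L. C. Mihalcea, Y. Wen, X. Yan, {\em A correspondence between the quantum K theory and quantum cohomology of Grassmannians}, arXiv:2406.13739.

\bibitem{GM} W. Gu, L. C. Mihalcea, E. Sharpe, W. Xu, H. Zhang, H. Zou, {\em Quantum K Whitney relations for partial flag varieties}, arXiv:2310.03826; {\em A Nakayama result for the quantum K theory of homogeneous spaces}, arXiv:2507.15183.

\bibitem{HKKR} T. Hoffmann, J. Kellendonk, N. Kutz, N. Reshetikhin, {\em Factorization dynamics and Coxeter--Toda lattices}, Comm. Math. Phys. 212 (2000).

\bibitem{Hu} I. Huq-Kuruvilla, {\em Quantum K-rings of partial flag varieties, Coulomb branches, and the Bethe ansatz}, preprint, 2024.

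\bibitem{IMT} H. Iritani, T. Milanov, V. Tonita, {\em Reconstruction and convergence in quantum $K$-theory via difference equations}, arXiv:1309.3750.

\bibitem{Ja} J. C. Jantzen, {\em Darstellungen halbeinfacher algebraischer Gruppen und zugeordnete kontravariante Formen}, Bonner Math. Schriften 67 (1973).

\bibitem{Ka1} S. Kato, {\em Loop structure on equivariant $K$-theory of semi-infinite flag manifolds}, arXiv:1805.01718.

\bibitem{Ka2} S. Kato, {\em On quantum $K$-groups of partial flag manifolds}, arXiv:1906.09343.

\bibitem{KL} D. Kazhdan, G. Lusztig, {\em Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).

\bibitem{Kim1} B. Kim, {\em On equivariant quantum cohomology}, Internat. Math. Res. Notices (1996).

\bibitem{Kim2} B. Kim, {\em Quantum cohomology of flag manifolds $G/B$ and quantum Toda lattices}, Ann. of Math. 149 (1999).

\bibitem{KP} B. Kim, R. Pandharipande, {\em The connectedness of the moduli space of maps to homogeneous spaces}, arXiv:math/0003168.

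\bibitem{KN} T. Kouno, S. Naito, {\em Borel-type presentation of the torus-equivariant quantum $K$-ring of flag manifolds of type $C$}, arXiv:2410.10575.

\bibitem{KLP} S. Kumar, G. Lusztig, D. Prasad, {\em Characters of simplylaced nonconnected groups versus characters of nonsimplylaced connected groups}, Contemp. Math. 478 (2009).

\bibitem{Lee} Y.-P. Lee, {\em Quantum $K$-theory, I: Foundations}, Duke Math. J. 121 (2004).

\bibitem{LNS} C. Lenart, S. Naito, D. Sagaki, {\em A general Chevalley formula for semi-infinite flag manifolds and quantum $K$-theory}, Selecta Math. 30 (2024).

\bibitem{MNS} T. Maeno, S. Naito, D. Sagaki, {\em A presentation of the torus-equivariant quantum $K$-theory ring of flag manifolds of type $A$, Part I: the defining ideal}, arXiv:2302.09485.

\bibitem{Ok} A. Okounkov, {\em Lectures on $K$-theoretic computations in enumerative geometry}, IAS/Park City Math. Ser. 24 (2017).

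\bibitem{STS} M. Semenov-Tian-Shansky, {\em Dressing transformations and Poisson group actions}, Publ. RIMS 21 (1985).

\bibitem{St1} R. Steinberg, {\em Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).

\bibitem{St2} R. Steinberg, {\em On a theorem of Pittie}, Topology 14 (1975).

\bibitem{To} B. To\"en, {\em Th\'eor\`emes de Riemann--Roch pour les champs de Deligne--Mumford}, $K$-Theory 18 (1999).

\bibitem{qT} {\em $q$-difference Toda Hamiltonians and quantum $K$-theory}, preprint, arXiv:2612.33879.

\end{thebibliography}

\end{document}
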